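\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}

\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Area}{\operatorname{Area}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Retractions onto Teichm\"uller disks]{Nonexpansive retractions onto Teichm\"uller disks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kra proved that a Teichm\"uller disk is a holomorphic retract of Teichm\"uller space when its quadratic differential has only zeros of even order. Markovic showed that this fails in general, and it is now known to fail for typical disks. We prove that the metric part of Kra's theorem holds with no condition on the zeros: every complex geodesic in the Teichm\"uller space of an arbitrary hyperbolic Riemann surface is the image of a retraction which does not increase the Teichm\"uller distance.

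For a surface of finite type the retraction is canonical. It is defined by minimizing an average of extremal lengths, it commutes with the stabilizer of the disk, and it is strictly contracting away from the disk. It follows that Teichm\"uller disks minimize area, and that a Teichm\"uller curve is the unique map of least energy in its homotopy class for the Teichm\"uller metric.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a hyperbolic Riemann surface, of finite or infinite type, and let $T(S)$ be its Teichm\"uller space with the Teichm\"uller distance $d$. We give the unit disk $\mathbb{D}$ the metric $|d\lambda|/(1-|\lambda|^2)$. A {\it complex geodesic} is the image $\Delta$ of a holomorphic isometric embedding $\tau:\mathbb{D}\to T(S)$. Each non-zero integrable holomorphic quadratic differential $\varphi$ generates a complex geodesic
$$
\tau(\lambda)=[\lambda\bar{\varphi}/|\varphi|],
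$$
called a {\it Teichm\"uller disk}. If $T(S)$ has finite dimension then all complex geodesics arise in this way, after a change of the base point. A {\it retraction} onto $\Delta$ is a map $r:T(S)\to\Delta$ which fixes each point of $\Delta$. It is {\it nonexpansive} if
$$
d(r(X),r(Y))\leq d(X,Y)
$$
for all $X,Y\in T(S)$. Since $d$ is the Kobayashi distance, a holomorphic retraction is nonexpansive.

Lempert \cite{Lempert} proved that the complex geodesics of a bounded convex domain are holomorphic retracts. Kra \cite{Kra} proved the same for a Teichm\"uller disk when all zeros of $\varphi$ on $S$ have even order (see also McMullen \cite{McMullen}). Markovic \cite{Markovic} found Teichm\"uller disks which are not holomorphic retracts. Kra's condition was shown to be necessary by Gekhtman and Markovic \cite{GM} for the five times punctured sphere and the twice punctured torus, and by Lin and Su \cite{LinSu} in genus two. Recently Apisa, Aygun, Novikov and Zimmer \cite{AANZ} proved that it is necessary for all punctured spheres, and for almost every differential in each component of a stratum outside five families. Lin and Markovic \cite{LinMarkovic} showed that all Teichm\"uller spaces of dimension at least two, with seven possible exceptions, contain complex geodesics which are not holomorphic retracts.

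These results leave open whether the obstruction is complex analytic or whether it is already present in the metric space $(T(S),d)$. As far as we know, the existence of a nonexpansive retraction has not been decided for any disk which is not a holomorphic retract. It does not follow from the fact that $\Delta$ is isometrically embedded (see Remark \ref{rem:real}). The usual argument for the closest point projection does not apply either, since $d$ is not non-positively curved (see \cite{Masur}). For coarse versions of projections onto Teichm\"uller geodesics and disks, see Minsky \cite{Minsky2} and Tang and Webb \cite{TW}.

Our main result is that there is no metric obstruction (see Theorems \ref{thm:finite} and \ref{thm:infinite}).

\begin{thm}
\label{thm:main}
Let $S$ be an arbitrary hyperbolic Riemann surface and let $\Delta$ be a complex geodesic in $T(S)$. Then there is a nonexpansive retraction
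$$
r:T(S)\to\Delta .
$$
\end{thm}

Suppose now that $S$ is of finite type, that is, a closed surface with finitely many punctures, and that $\Delta$ is generated by a differential $\varphi$ of norm one. For $v\in\mathbb{C}$, let $F_v$ be the horizontal foliation of $v^2\varphi$ and let $\Ext_X(F_v)$ be its extremal length on $X\in T(S)$. When $Z\in\Delta$, the set $D_Z=\{v:\Ext_Z(F_v)\leq 1\}$ is an ellipse of area $\pi$. We put
$$
E(X,Z)=\frac{2}{\pi}\int_{D_Z}\Ext_X(F_v)\,dm(v),
$$
where $m$ is the Lebesgue measure. This function gives an explicit retraction (see Theorem \ref{thm:finite}).

\begin{thm}
Let $S$ be of finite type. For each $X\in T(S)$, the function $E(X,\cdot)$ has a unique minimum point $r(X)\in\Delta$. The map $r$ is a retraction of class $C^1$ which commutes with the stabilizer of $\Delta$ in the mapping class group. Moreover,
$$
d(r(X),r(Y))<d(X,Y)
$$
unless $X=Y$ or both points belong to $\Delta$.
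\end{thm}

To define a map as the minimum point of an average, and to estimate it by implicit differentiation, is the barycenter method of Douady and Earle \cite{DE} and of Besson, Courtois and Gallot \cite{BCG}. The difficulty here is to obtain the constant $1$. In Kra's situation the foliations $F_v$ are given by cohomology classes, whose harmonic representatives on $X$ depend linearly on $v$. In the presence of odd zeros we work instead with the quadratic differentials $q_v$ on $X$ whose horizontal foliations are $F_v$. Their zeros move with $v$ and their square roots cannot be added. We compare them by applying the length-area method to their heights, and we obtain the following sharp inequality (see Theorem \ref{thm:inequality}).

\begin{thm}
Let $S$ be of finite type. For each $X\in T(S)$,
$$
\Big\|\,2\int_0^{2\pi}\cos 2\theta\; q_{e^{i\theta}}\,d\theta\,\Big\|\leq\int_0^{2\pi}(1+3\cos 4\theta)\,\|q_{e^{i\theta}}\|\,d\theta ,
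$$
where $\|\cdot\|$ is the $L^1$-norm. The inequality is strict when $X\notin\Delta$.
\end{thm}

Note that the weight on the right changes sign. Up to a common factor, the left side is the norm of a mixed second derivative of $E$ and the right side is the second derivative of $E$ along $\Delta$.

A nonexpansive retraction reduces minimization problems in $T(S)$ to the same problems in the hyperbolic plane. We show that complex geodesics minimize area, and that for surfaces of finite type a shortest network with terminals in $\Delta$ lies in $\Delta$ (see Propositions \ref{prop:area} and \ref{prop:network}). The equivariance of $r$ gives a statement about Teichm\"uller curves (see Theorem \ref{thm:energy}).

\begin{thm}
Let $S$ be of finite type and let $G$ be a group of mapping classes which acts freely on a Teichm\"uller disk $\Delta$ with a quotient $C$ of finite area. Every $G$-equivariant map $f:\Delta\to T(S)$ of class $C^1$ satisfies
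$$
\int_C\|df\|^2\,dA\geq\Area(C),
$$
and equality holds only for the inclusion.
\end{thm}

\section{Teichm\"uller spaces and measured foliations}

For a Riemann surface $X$, we write $A(X)$ for the space of holomorphic quadratic differentials $q$ with $\|q\|=\int_X|q|<\infty$. The space $T(S)$ consists of the Teichm\"uller classes $[\mu]$ of Beltrami coefficients on $S$, and $d$ is one half of the logarithm of the least dilatation. A bounded Beltrami differential $\mu$ on $X$ represents a tangent vector $\xi$ to $T(S)$ at $X$. The infinitesimal form of $d$ is
$$
\|\xi\|=\sup\Big\{\Big|\int_X\mu q\Big| : q\in A(X),\ \|q\|\leq 1\Big\}
$$
(see \cite{GardinerBook}).

In Sections 2--5 the surface $S$ is hyperbolic and of finite type, and $T(S)$ is not a point. Let $\mathcal{S}$ be the set of homotopy classes of essential, non-peripheral simple closed curves. Let $MF$ be the space of measured foliations, including zero, with the continuous intersection pairing $i$. Weighted elements of $\mathcal{S}$ are dense in $MF$.

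The {\it height} of $\gamma\in\mathcal{S}$ for $q\in A(X)$ is
$$
h_q(\gamma)=\inf_{\gamma'}\int_{\gamma'}|\Im\sqrt{q}\,|,
$$
where $\gamma'$ runs over the rectifiable closed curves in the class $\gamma$. It equals $i(F,\gamma)$, where $F$ is the horizontal foliation of $q$. The vertical foliation $F'$ of $q$ is the horizontal foliation of $-q$, and $i(F,F')=\|q\|$. For a conformal metric $\rho$ on $X$, let $\ell_\rho(\gamma)$ be the infimum of the $\rho$-lengths of the same curves. The {\it extremal length} of $\gamma$ is $\Ext_X(\gamma)=\sup_\rho\ell_\rho(\gamma)^2/\Area(\rho)$.

We use the following classical facts. For surfaces with punctures, see \cite{GardinerActa}, \cite{GardinerBook} and \cite{GardinerMasur}.

\begin{enumerate}
\item[(a)] (Hubbard and Masur \cite{HM}.) For $X\in T(S)$ and $F\in MF$ there is a unique $q(X,F)\in A(X)$ whose horizontal foliation is $F$. It depends continuously on the pair $(X,F)$.

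\item[(b)] (Kerckhoff \cite{Kerckhoff}.) The function $\Ext_X(F)=\|q(X,F)\|$ is the continuous extension to $MF$ of $t\gamma\mapsto t^2\Ext_X(\gamma)$.

\item[(c)] (Gardiner \cite{GardinerActa}, see also \cite{GardinerMasur}.) The function $X\mapsto\Ext_X(F)$ is of class $C^1$. Its derivative in the direction $\mu$ is $2\Re\int_X\mu\, q(X,F)$.

\item[(d)] (Gardiner and Masur \cite{GardinerMasur}.) The horizontal and vertical foliations of a non-zero $q\in A(X)$ together determine the point $X\in T(S)$.

\item[(e)] (Minsky \cite{Minsky1}.) For all $F,F'\in MF$ we have $i(F,F')^2\leq\Ext_X(F)\Ext_X(F')$.
\end{enumerate}

The next two lemmas are known forms of the minimal norm property (see Marden and Strebel \cite{MS}, and \cite{GardinerActa}, \cite{GardinerMasur}). We include their short proofs. It matters to us that the metric in the first lemma need not come from a quadratic differential.

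\begin{lem}
\label{lem:length-area}
Let $q\in A(X)$ and let $\rho\geq 0$ be a continuous conformal metric on $X$. If $\ell_\rho(\gamma)\geq h_q(\gamma)$ for all $\gamma\in\mathcal{S}$, then
$$
\|q\|\leq\Area(\rho).
$$
\end{lem}

\begin{proof}
We may assume that $q\neq 0$ and that $\Area(\rho)$ is finite. Choose weighted curves $t_k\gamma_k$ which converge to the vertical foliation of $q$. Then $t_kh_q(\gamma_k)\to\|q\|$, and $t_k^2\Ext_X(\gamma_k)\to\|q\|$ by (b). On the other hand,
$$
h_q(\gamma_k)^2\leq\ell_\rho(\gamma_k)^2\leq\Ext_X(\gamma_k)\Area(\rho).
$$
We multiply by $t_k^2$ and pass to the limit to get $\|q\|^2\leq\|q\|\Area(\rho)$.
\end{proof}

\begin{lem}
\label{lem:dirichlet}
Let $F$ be the horizontal foliation of a non-zero $\psi\in A(S)$ and let $X=[\mu]$. Then
$$
\Ext_X(F)\leq\int_S\frac{\big|1+\mu\psi/|\psi|\big|^2}{1-|\mu|^2}\,|\psi| .
$$
\end{lem}

\begin{proof}
Suppose first that $\mu$ is smooth, so that the quasiconformal map $f:S\to X$ with coefficient $\mu$ is a diffeomorphism. Let $\rho$ be the conformal metric on $X$ whose density in a chart is the Euclidean norm of the covector $\pm f_*(\Im\sqrt{\psi})$. It is continuous, and $\ell_\rho(\gamma)\geq i(F,\gamma)$ for all $\gamma$. In a natural parameter $z$ of $\psi$ this density is $|1+\mu|/(|f_z|(1-|\mu|^2))$, while the Jacobian of $f$ is $|f_z|^2(1-|\mu|^2)$. Hence $\Area(\rho)$ is the integral in the statement, and Lemma \ref{lem:length-area} applies to $q(X,F)$.

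A general $\mu$ is the almost everywhere limit of smooth $\mu_j$ with $\|\mu_j\|_\infty\leq\|\mu\|_\infty$. Since $S$ is of finite type, $[\mu_j]\to[\mu]$. The inequality passes to the limit by (a) and dominated convergence.
\end{proof}

\section{Directional foliations of a Teichm\"uller disk}

\subsection{The plane of foliations}
\label{sec:plane}

Fix $\varphi\in A(S)$ with $\|\varphi\|=1$, and let $\Delta=\tau(\mathbb{D})$ be its Teichm\"uller disk. For $v\in\mathbb{C}$, the horizontal foliation $F_v$ of $v^2\varphi$ has the transverse measure $|\Im(v\,dz)|$, where $z$ is a natural parameter of $\varphi$.

The surface $\tau(\lambda)$ carries a differential $\varphi_\lambda$ of norm one with the natural parameter
$$
z_\lambda=\frac{z+\lambda\bar{z}}{\sqrt{1-|\lambda|^2}} .
$$
A direct computation gives
$$
\Im(v\,dz)=\Im\big(L_\lambda(v)\,dz_\lambda\big),\qquad L_\lambda(v)=\frac{v+\bar{\lambda}\bar{v}}{\sqrt{1-|\lambda|^2}} .
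$$
Thus $F_v$ is also the horizontal foliation of $L_\lambda(v)^2\varphi_\lambda$, and
\begin{equation}
\label{eq:Q}
Q_\lambda(v):=\Ext_{\tau(\lambda)}(F_v)=|L_\lambda(v)|^2,\qquad Q_\lambda(e^{i\theta})=\frac{|1+\lambda e^{2i\theta}|^2}{1-|\lambda|^2}.
\end{equation}

The differentials of norm one which generate $\Delta$ are exactly the $e^{i\alpha}\varphi_\lambda$, and the real linear map $L_\lambda$ has determinant one. Therefore $\Delta$ determines the map $v\mapsto F_v$ up to a linear, area preserving change of the variable $v$. By choosing the generating differential, we can arrange that any given unit tangent vector to $\Delta$ is the initial velocity of the geodesic $s\mapsto\tau(\tanh s)$.

\begin{lem}
\label{lem:subadditive}
For all $v,w\in\mathbb{C}$ and $\gamma\in\mathcal{S}$,
$$
i(F_{v+w},\gamma)\leq i(F_v,\gamma)+i(F_w,\gamma).
$$
\end{lem}

\begin{proof}
In the metric completion of $(S,|\varphi|)$, the class $\gamma$ has a geodesic representative made of finitely many saddle connections. Let $\pm z_1,\ldots,\pm z_k\in\mathbb{C}$ be their holonomy vectors. This representative realizes the intersection numbers with all directional foliations at once (see \cite[Section 2.4]{DLR}), so that
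$$
i(F_v,\gamma)=\sum_{j=1}^k|\Im(vz_j)| .
$$
The right side is a seminorm in $v$.
\end{proof}

\subsection{From heights to a triangle inequality}
\label{sec:triangle}

Fix an arbitrary $X\in T(S)$ and put $q_v=q(X,F_v)$. Then $q_v$ is continuous in $v$, it is non-zero for $v\neq 0$, and $q_{tv}=t^2q_v$ for real $t$.

Fix also a non-zero $\psi\in A(X)$. Away from the zeros of $\psi$ we write $q_v=f_v^2\,\psi$. The function $f_v$ is defined only up to sign, but $|\Re f_v|$ and $|\Im f_v|$ are well defined. We set
$$
a(v)=\Big(\int_X|\Re f_v|^2\,|\psi|\Big)^{1/2},\qquad b(v)=\Big(\int_X|\Im f_v|^2\,|\psi|\Big)^{1/2}.
$$
These numbers satisfy
\begin{equation}
\label{eq:ab}
a(v)^2+b(v)^2=\|q_v\|,\qquad a(v)^2-b(v)^2=\Re\int_X\frac{\bar{\psi}}{|\psi|}\,q_v .
\end{equation}
It follows that the map
$$
P:\mathbb{C}\to\mathbb{R}^2,\qquad P(v)=(a(v),b(v)),
$$
is continuous, and that $P(tv)=|t|P(v)$ for real $t$. The following property of $P$ is our substitute for linearity. The norm on $\mathbb{R}^2$ is the Euclidean one.

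\begin{prop}
\label{prop:triangle}
For all $v,w\in\mathbb{C}$,
$$
|P(v+w)|\leq|P(v)+P(w)| .
$$
\end{prop}

\begin{proof}
Consider the conformal metric
$$
\rho=\max\big\{|\sqrt{q_v}+\sqrt{q_w}|,\ |\sqrt{q_v}-\sqrt{q_w}|\big\}.
$$
It does not depend on the signs of the two square roots, so it is a continuous metric on all of $X$. For real numbers we have $|x|+|y|=\max\{|x+y|,|x-y|\}$. Hence
$$
|\Im\sqrt{q_v}|+|\Im\sqrt{q_w}|\leq\rho
$$
on every tangent vector. We integrate along closed curves and use Lemma \ref{lem:subadditive} to get
$$
\ell_\rho(\gamma)\geq h_{q_v}(\gamma)+h_{q_w}(\gamma)\geq h_{q_{v+w}}(\gamma)
$$
for all $\gamma\in\mathcal{S}$. By Lemma \ref{lem:length-area}, $|P(v+w)|^2=\|q_{v+w}\|\leq\Area(\rho)$.

For either choice of the sign,
$$
|f_v\pm f_w|^2\leq(|\Re f_v|+|\Re f_w|)^2+(|\Im f_v|+|\Im f_w|)^2 .
$$
The triangle inequality in $L^2(X,|\psi|)$ now gives
$$
\Area(\rho)\leq(a(v)+a(w))^2+(b(v)+b(w))^2=|P(v)+P(w)|^2 .
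$$
\end{proof}

\section{An integral inequality for quadratic differentials}

We first turn Proposition \ref{prop:triangle} into an inequality between Fourier coefficients. This step concerns only functions of one variable, and it assumes no differentiability. All integrals without limits in this section are over $[0,2\pi]$ with respect to $d\theta$.

\begin{lem}
\label{lem:fourier}
Let $p=(a,b):\mathbb{R}/2\pi\mathbb{Z}\to\mathbb{R}^2$ be continuous. Suppose that
\begin{equation}
\label{eq:midpoint}
2\cos h\,|p(\theta)|\leq|p(\theta+h)+p(\theta-h)|
\end{equation}
for all $\theta$ and all $0<h<\pi/2$. Then
$$
2\int\cos 2\theta\,(a^2-b^2)\leq\int(1+3\cos 4\theta)(a^2+b^2).
$$
If equality holds, then $a(\pi/2)=b(0)=0$.
\end{lem}

\begin{proof}
By (\ref{eq:midpoint}) and the parallelogram law,
$$
|p(\theta+h)-p(\theta-h)|^2\leq 2|p(\theta+h)|^2+2|p(\theta-h)|^2-4\cos^2h\,|p(\theta)|^2 .
$$
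Let $g\geq 0$ be smooth and $2\pi$-periodic. We multiply by $g(\theta)/4h^2$, integrate, and translate the variable in the first two terms on the right. This gives
$$
\int g(\theta)\Big|\frac{p(\theta+h)-p(\theta-h)}{2h}\Big|^2\leq\int\frac{g(\theta+h)+g(\theta-h)-2\cos^2h\;g(\theta)}{2h^2}\,|p(\theta)|^2 .
$$
The choice $g=1$ shows that the difference quotients on the left are bounded in $L^2$. Hence $p$ is absolutely continuous with $p'\in L^2$, and the quotients converge to $p'$ in $L^2$. Letting $h\to 0$ for a general $g$, we obtain
\begin{equation}
\label{eq:weighted}
\int g\,(a'^2+b'^2)\leq\int\Big(g+\frac{g''}{2}\Big)(a^2+b^2).
\end{equation}

Write $s=\sin\theta$ and $c=\cos\theta$, and take
$$
g=2s^2c^2=\frac{1-\cos 4\theta}{4},\qquad\text{so that}\qquad g+\frac{g''}{2}=2-14s^2c^2 .
$$
We have $(s^3c)'=3s^2c^2-s^4$ and $(sc^3)'=c^4-3s^2c^2$. Expanding the squares and integrating the mixed terms by parts, we find
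\begin{align*}
\int 2s^2(ca'+sa)^2&=\int g\,a'^2+\int(4s^4-6s^2c^2)\,a^2,\\
\int 2c^2(sb'-cb)^2&=\int g\,b'^2+\int(4c^4-6s^2c^2)\,b^2 .
\end{align*}
We add these two identities and apply (\ref{eq:weighted}):
\begin{multline}
\label{eq:squares}
\int 2s^2(ca'+sa)^2+\int 2c^2(sb'-cb)^2\\
\leq\int(2-20s^2c^2+4s^4)\,a^2+\int(2-20s^2c^2+4c^4)\,b^2 .
\end{multline}
Since $\cos 4\theta=1-8s^2c^2$ and $\cos 2\theta=1-2s^2=2c^2-1$, the two coefficients on the right are
\begin{align*}
2-20s^2c^2+4s^4&=1+3\cos 4\theta-2\cos 2\theta,\\
2-20s^2c^2+4c^4&=1+3\cos 4\theta+2\cos 2\theta .
\end{align*}
The left side of (\ref{eq:squares}) is non-negative, which proves the inequality.

In the case of equality, $ca'+sa=0$ and $sb'-cb=0$ almost everywhere. Then $a/\cos\theta$ and $b/\sin\theta$ are constant on $(0,\pi/2)$, and continuity gives $a(\pi/2)=b(0)=0$.
\end{proof}

\begin{thm}
\label{thm:inequality}
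Let $X\in T(S)$ and $q_v=q(X,F_v)$. Then
\begin{equation}
\label{eq:main}
\Big\|\,2\int\cos 2\theta\;q_{e^{i\theta}}\Big\|\leq\int(1+3\cos 4\theta)\,\|q_{e^{i\theta}}\| .
\end{equation}
The right side is positive, and the inequality is strict if $X\notin\Delta$.
\end{thm}

\begin{proof}
Let $\Psi=2\int\cos 2\theta\,q_{e^{i\theta}}\in A(X)$. We apply the construction of Section \ref{sec:triangle} with $\psi=\Psi$ if $\Psi\neq 0$, and with any non-zero $\psi$ otherwise. Put $p(\theta)=P(e^{i\theta})$. Since
$$
e^{i(\theta+h)}+e^{i(\theta-h)}=2\cos h\;e^{i\theta},
$$
Proposition \ref{prop:triangle} shows that $p$ satisfies (\ref{eq:midpoint}). By (\ref{eq:ab}) we have $|p(\theta)|^2=\|q_{e^{i\theta}}\|$ and
$$
\|\Psi\|=\Re\int_X\frac{\bar{\psi}}{|\psi|}\,\Psi=2\int\cos 2\theta\,\big(a(e^{i\theta})^2-b(e^{i\theta})^2\big).
$$
Thus (\ref{eq:main}) follows from Lemma \ref{lem:fourier}.

Suppose that equality holds. By the same lemma, $f_1$ is real and $f_i$ is purely imaginary. The meromorphic functions $q_1/\psi$ and $q_i/\psi$ are then real, hence constant, and they have opposite signs. So $q_i=-e^{-4s}q_1$ for some real $s$. The differential $e^{-2s}q_1$ has the horizontal foliation $e^{-s}F_1$ and the vertical foliation $e^{s}F_i$. The differential $\varphi_{\tanh s}$ has the same two foliations, because its natural parameter is $e^s\Re z+ie^{-s}\Im z$. By (d),
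$$
X=\tau(\tanh s)\in\Delta .
$$

Finally, the right side of (\ref{eq:main}) is clearly positive when the inequality is strict. In the case of equality, (\ref{eq:Q}) gives $\|q_{e^{i\theta}}\|=\cosh 2s+\sinh 2s\cos 2\theta$, and the right side equals $2\pi\cosh 2s$.
\end{proof}

For $X=\tau(0)$ we have $q_{e^{i\theta}}=e^{2i\theta}\varphi$, and both sides of (\ref{eq:main}) are equal to $2\pi$.

\section{The retraction for surfaces of finite type}

\begin{definition}
For $X\in T(S)$ and $Z\in\Delta$, let $D_Z=\{v\in\mathbb{C}:\Ext_Z(F_v)\leq 1\}$ and
$$
E(X,Z)=\frac{2}{\pi}\int_{D_Z}\Ext_X(F_v)\,dm(v).
$$
\end{definition}

By Section \ref{sec:plane}, the function $E$ depends only on $\Delta$ and not on the generating differential. In particular,
\begin{equation}
\label{eq:invariance}
E(gX,gZ)=E(X,Z)
\end{equation}
for each mapping class $g$ which preserves $\Delta$. In polar coordinates,
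\begin{equation}
\label{eq:polar}
E(X,\tau(\lambda))=\frac{1}{2\pi}\int_0^{2\pi}\frac{\Ext_X(F_{e^{i\theta}})}{Q_\lambda(e^{i\theta})^2}\,d\theta .
\end{equation}
Hence $E$ is smooth in $\lambda$. By (a) and (c), its derivatives in $\lambda$ are of class $C^1$ on $T(S)\times\mathbb{D}$.

From (\ref{eq:Q}) and (\ref{eq:polar}) we get $E(\tau(\lambda),\tau(0))=(1+|\lambda|^2)/(1-|\lambda|^2)$. Any point of $\Delta$ can serve as $\tau(0)$, so
\begin{equation}
\label{eq:cosh}
E(Z',Z)=\cosh 2d(Z',Z)\qquad\text{for all }Z,Z'\in\Delta .
\end{equation}

We also need the derivatives of $E$ along $\Delta$. For $\lambda=\tanh s$ we have $Q_\lambda(e^{i\theta})=\cosh 2s+\sinh 2s\cos 2\theta$, and therefore
$$
Q_\lambda(e^{i\theta})^{-2}=1-4s\cos 2\theta+2s^2(1+3\cos 4\theta)+O(s^3).
$$
Let $E_1(X)$ and $E_2(X)$ be the first and second derivatives of $s\mapsto E(X,\tau(\tanh s))$ at $s=0$. Then
\begin{align}
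\label{eq:first}
E_1(X)&=-\frac{2}{\pi}\int_0^{2\pi}\cos 2\theta\;\Ext_X(F_{e^{i\theta}})\,d\theta,\\
\label{eq:second}
E_2(X)&=\frac{2}{\pi}\int_0^{2\pi}(1+3\cos 4\theta)\Ext_X(F_{e^{i\theta}})\,d\theta .
\end{align}
Since $\tanh s=s+O(s^3)$, these are also the first two partial derivatives with respect to $\Re\lambda$ at $\lambda=0$.

\begin{thm}
\label{thm:finite}
Let $S$ be of finite type and let $\Delta\subset T(S)$ be a Teichm\"uller disk. For each $X\in T(S)$, the function $E(X,\cdot)$ has a unique minimum point $r(X)\in\Delta$. The map $r:T(S)\to\Delta$ is a retraction of class $C^1$, and it commutes with every mapping class which preserves $\Delta$. Every tangent vector $\xi$ at $X$ satisfies
\begin{equation}
\label{eq:contraction}
\|dr(\xi)\|\leq\|\xi\|,
\end{equation}
with strict inequality if $X\notin\Delta$ and $\xi\neq 0$. Consequently
$$
d(r(X),r(Y))\leq d(X,Y),
$$
with strict inequality unless $X=Y$ or $X,Y\in\Delta$.
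\end{thm}

\begin{proof}
By Theorem \ref{thm:inequality} and (\ref{eq:second}), we have $E_2(X)>0$. This holds for every choice of the generating differential, so the Hessian of $E(X,\cdot)$ for the hyperbolic metric is positive definite at every point of $\Delta$. By continuity and homogeneity there is $\delta>0$, depending on $X$, such that $\Ext_X(F_v)\geq\delta|v|^2=\delta\Ext_{\tau(0)}(F_v)$. Then (\ref{eq:cosh}) gives
$$
E(X,Z)\geq\delta\cosh 2d(\tau(0),Z).
$$
Thus $E(X,\cdot)$ is proper and strictly convex. It has a unique critical point $r(X)$, which is its minimum point. The implicit function theorem shows that $r$ is of class $C^1$. It fixes $\Delta$ by (\ref{eq:cosh}), and it is equivariant by (\ref{eq:invariance}).

Let $\xi$ be a tangent vector at $X$, represented by a Beltrami differential $\mu$, and put $\kappa=\|dr(\xi)\|$. Choose the generating differential so that $r(X)=\tau(0)$ and $dr(\xi)$ is $\kappa$ times the initial velocity of $s\mapsto\tau(\tanh s)$. The partial derivative of $E$ with respect to $\Re\lambda$ vanishes on the graph of $r$. Differentiating this identity in the direction $\xi$, we get
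$$
dE_1(\xi)+\kappa E_2(X)=0 .
$$
We compute $dE_1(\xi)$ from (\ref{eq:first}) and (c), and then apply Theorem \ref{thm:inequality} and (\ref{eq:second}):
\begin{align*}
\kappa E_2(X)&=\frac{2}{\pi}\,\Re\int_X\mu\,\Big(2\int_0^{2\pi}\cos 2\theta\;q_{e^{i\theta}}\,d\theta\Big)\\
&\leq\frac{2}{\pi}\,\|\xi\|\,\Big\|\,2\int_0^{2\pi}\cos 2\theta\;q_{e^{i\theta}}\,d\theta\,\Big\|\leq\|\xi\|\,E_2(X).
\end{align*}
The last inequality is strict when $X\notin\Delta$ and $\xi\neq 0$. Since $E_2(X)>0$, this proves (\ref{eq:contraction}) and the statement about its strictness.

The estimate for distances follows by integrating (\ref{eq:contraction}) along the Teichm\"uller geodesic from $X$ to $Y$. If $X\neq Y$ and one of the two points is outside the closed set $\Delta$, then so is a subarc of this geodesic, and the estimate is strict.
\end{proof}

\section{Complex geodesics in infinite-dimensional Teichm\"uller spaces}

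In this section $S=\mathbb{H}/\Gamma$ is a hyperbolic surface which is not of finite type, where $\mathbb{H}$ is the upper half-plane. The torsion-free Fuchsian group $\Gamma$ may be trivial. A complex geodesic in $T(S)$ need not be generated by a quadratic differential. We obtain a retraction onto it as a limit of the retractions of Section 5.

The approximation in the next lemma is due to Gardiner \cite{GardinerApprox}. We prove it in the form in which it is used here.

\begin{lem}
\label{lem:approx}
There are hyperbolic surfaces $S_n$ of finite type and complex linear isometries $\mu\mapsto\mu^{(n)}$ from the bounded Beltrami differentials on $S$ into those on $S_n$ with the following properties.
\begin{enumerate}
\item[(i)] The formula $\pi_n[\mu]=[\mu^{(n)}]$ defines a nonexpansive map $\pi_n:T(S)\to T(S_n)$.
\item[(ii)] If $\mu$ represents a tangent vector of norm $k$ to $T(S)$ and $\mu^{(n)}$ represents a tangent vector of norm $k_n$ to $T(S_n)$, then $\liminf_n k_n\geq k$.
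\end{enumerate}
\end{lem}

\begin{proof}
Exhaust $\Gamma$ by an increasing sequence of finitely generated subgroups $\Gamma_n$. None of them is a lattice, so their limit sets $\Lambda_n$ are nowhere dense in $\mathbb{R}\cup\{\infty\}$. Choose increasing finite sets $B_n\subset\mathbb{R}$, each with at least four points, whose union is dense. Put
$$
\Omega_n=\hat{\mathbb{C}}\setminus(\Lambda_n\cup\Gamma_nB_n),\qquad S_n=\Omega_n/\Gamma_n .
$$
Then $S_n$ is the double of $\mathbb{H}/\Gamma_n$ with finitely many points removed, so it is a hyperbolic surface of finite type. We regard $\mu$ as a $\Gamma$-invariant differential on $\mathbb{H}$ and extend it by zero to the lower half-plane. Its projection to $S_n$ is $\mu^{(n)}$.

Suppose that $[\mu]=[\nu]$ in $T(S)$. The normalized quasiconformal maps $w^\mu$ and $w^\nu$ of $\hat{\mathbb{C}}$ with the extended coefficients agree outside $\mathbb{H}$. So $w=(w^\nu)^{-1}\circ w^\mu$ is the identity outside $\mathbb{H}$, and it commutes with $\Gamma$. For $z\in\mathbb{H}$, move $w(z)$ to $z$ along the hyperbolic geodesic at constant speed, and keep all other points fixed. This is a $\Gamma_n$-equivariant homotopy of maps of $\Omega_n$. Hence $w$ induces a quasiconformal map of $S_n$ homotopic to the identity, and $[\mu^{(n)}]=[\nu^{(n)}]$. Thus $\pi_n$ is well defined. It is nonexpansive because the extension by zero does not change $\|(\mu-\nu)/(1-\bar{\mu}\nu)\|_\infty$ for any pair $\mu,\nu$.

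To prove (ii), pass to a subsequence along which $k_n$ converges to its lower limit $k'$. By the Hahn--Banach theorem there is a Beltrami differential $\nu_n$ on $S_n$ with $\|\nu_n\|_\infty=k_n$ which has the same pairing with $A(S_n)$ as $\mu^{(n)}$. We lift $\nu_n$ to $\Omega_n$, which has full measure in $\mathbb{C}$. If $R$ is a rational function which is integrable on $\mathbb{C}$ and has its poles in $B_n$, then the Poincar\'e series of $R\,dz^2$ for $\Gamma_n$ belongs to $A(S_n)$. Unfolding the pairing gives
$$
\int_{\mathbb{C}}(\nu_n-\mu)R=0 .
$$
Let $\nu$ be a weak* limit point of the $\nu_n$. It is $\Gamma$-invariant, $\|\nu\|_\infty\leq k'$, and $\nu-\mu$ annihilates all integrable rational functions with poles in $\bigcup_nB_n$. By the approximation theorem of Bers \cite{Bers}, these functions are dense in the space of integrable holomorphic functions on $\mathbb{C}\setminus\mathbb{R}$. So $\nu-\mu$ annihilates the integrable holomorphic functions on $\mathbb{H}$. Every element of $A(S)$ is the Poincar\'e series of such a function (see \cite{GardinerBook}). Therefore $\nu|_{\mathbb{H}}$ and $\mu$ represent the same tangent vector to $T(S)$, and $k\leq k'$.
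\end{proof}

\begin{thm}
\label{thm:infinite}
Let $S$ be a hyperbolic surface which is not of finite type, and let $\tau:\mathbb{D}\to T(S)$ be a holomorphic isometric embedding. Then there is a nonexpansive map $R:T(S)\to\mathbb{D}$ such that
$$
R\circ\tau=\mathrm{id}.
$$
In particular, $\tau\circ R$ is a nonexpansive retraction onto $\tau(\mathbb{D})$.
\end{thm}

\begin{proof}
After a change of the base point we have $\tau(0)=[0]$. Earle, Kra and Krushkal \cite{EKK} proved that a holomorphic map from $\mathbb{D}$ to $T(S)$ has a holomorphic lift to the unit ball of Beltrami coefficients, and that the lift of $\tau(0)$ can be prescribed. So $\tau(\lambda)=[\mu_\lambda]$, where $\mu_\lambda$ is holomorphic in $\lambda$ and $\mu_0=0$. The Schwarz lemma gives $\|\mu_\lambda\|_\infty\leq|\lambda|$.

The derivative $\dot{\mu}$ of $\mu_\lambda$ at $0$ satisfies $\|\dot{\mu}\|_\infty\leq 1$, and it represents a tangent vector of norm one because $\tau$ is an isometry. By Lemma \ref{lem:approx}, for large $n$ there are $\psi_n\in A(S_n)$ with $\|\psi_n\|=1$ such that $\int_{S_n}\dot{\mu}^{(n)}\psi_n\to 1$. Let $\tau_n:\mathbb{D}\to T(S_n)$ parametrize the Teichm\"uller disk of $\psi_n$. We write $F^n_v$, $E^n$ and $r_n$ for its foliations, its function $E$ and its retraction from Theorem \ref{thm:finite}. The maps
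$$
R_n=\tau_n^{-1}\circ r_n\circ\pi_n:T(S)\to\mathbb{D}
$$
are nonexpansive, and $R_n(\tau(0))=0$. We claim that
\begin{equation}
\label{eq:limit}
R_n(\tau(\lambda))\to\lambda\qquad\text{for each }\lambda\in\mathbb{D}.
\end{equation}

The holomorphic functions $m_n(\lambda)=\int_{S_n}\mu_\lambda^{(n)}\psi_n$ satisfy $|m_n(\lambda)|\leq|\lambda|$ and $m_n'(0)\to 1$. By normality and the equality case of the Schwarz lemma, $m_n(\lambda)\to\lambda$. Now fix $\lambda$, and consider the function $\sigma_n=\mu_\lambda^{(n)}\psi_n/|\psi_n|$ on $S_n$. Since $|\sigma_n|\leq|\lambda|$,
\begin{equation}
\label{eq:L2}
\int_{S_n}|\sigma_n-\lambda|^2\,|\psi_n|\leq 2|\lambda|^2-2\Re\big(\bar{\lambda}\,m_n(\lambda)\big)\to 0 .
\end{equation}
Put $X_n=\pi_n(\tau(\lambda))$. Lemma \ref{lem:dirichlet}, applied to $e^{2i\theta}\psi_n$, gives
$$
\Ext_{X_n}(F^n_{e^{i\theta}})\leq\int_{S_n}\frac{|1+\sigma_ne^{2i\theta}|^2}{1-|\sigma_n|^2}\,|\psi_n| .
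$$
The integrand is a Lipschitz function of $\sigma_n$ on the disk of radius $|\lambda|$, uniformly in $\theta$. By (\ref{eq:L2}) and (\ref{eq:Q}), the right side converges uniformly to $Q_\lambda(e^{i\theta})$. Hence there are positive $\epsilon_n\to 0$ such that
\begin{equation}
\label{eq:upper}
\Ext_{X_n}(F^n_v)\leq(1+\epsilon_n)\,Q_\lambda(v)\qquad\text{for all }v\in\mathbb{C}.
\end{equation}

Given $v\neq 0$, define $w$ by $L_\lambda(w)=iL_\lambda(v)$. Then $F^n_v$ and $F^n_w$ are the horizontal and vertical foliations of one differential on $\tau_n(\lambda)$, so $i(F^n_v,F^n_w)=Q_\lambda(v)=Q_\lambda(w)$. By (e) and by (\ref{eq:upper}) for $w$,
$$
\Ext_{X_n}(F^n_v)\geq\frac{Q_\lambda(v)^2}{\Ext_{X_n}(F^n_w)}\geq\frac{Q_\lambda(v)}{1+\epsilon_n}.
$$
Thus the functions $E^n(X_n,\cdot)$ and $E^n(\tau_n(\lambda),\cdot)$ agree up to the factor $1+\epsilon_n$. We use (\ref{eq:cosh}) and the minimizing property of $r_n(X_n)$ to conclude that
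\begin{align*}
\cosh 2d\big(\tau_n(\lambda),r_n(X_n)\big)&\leq(1+\epsilon_n)\,E^n(X_n,r_n(X_n))\\
&\leq(1+\epsilon_n)\,E^n(X_n,\tau_n(\lambda))\leq(1+\epsilon_n)^2 .
\end{align*}
This proves (\ref{eq:limit}).

For each $X\in T(S)$, all points $R_n(X)$ lie in the closed hyperbolic disk of radius $d(\tau(0),X)$ about $0$. By Tychonoff's theorem, the sequence $R_n$ has a cluster point $R$ in the topology of pointwise convergence. The map $R$ is nonexpansive, and $R\circ\tau=\mathrm{id}$ by (\ref{eq:limit}).
\end{proof}

Theorems \ref{thm:finite} and \ref{thm:infinite} together prove Theorem \ref{thm:main}.

\begin{rem}
\label{rem:real}
For $S$ of finite type, Antonakoudis \cite{Antonakoudis} proved that every isometric copy of $\mathbb{D}$ in $T(S)$ is a Teichm\"uller disk. So all such copies are nonexpansive retracts. This is false in every infinite-dimensional Teichm\"uller space, and $\tau$ must be assumed holomorphic in Theorem \ref{thm:infinite}.

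Indeed, by Earle and Li \cite{EL} such a space contains an isometric copy of the unit ball of $\ell^\infty$ with its Kobayashi distance. The real points of this ball form an isometric copy of the real Banach space $\ell^\infty$, which contains an isometric copy of the separable metric space $\mathbb{D}$. Take three points of this copy at mutual distance $2$. The closed unit balls about them have a common point in $\ell^\infty$ but not in $\mathbb{D}$, so no nonexpansive retraction exists.
\end{rem}

\section{Minimizing properties of Teichm\"uller disks and Teichm\"uller curves}

We begin with Plateau's problem for a curve in a complex geodesic. Let $\mathcal{H}^2$ be the two-dimensional Hausdorff measure of the distance $d$.

\begin{prop}
\label{prop:area}
Let $S$ be an arbitrary hyperbolic surface, let $\Delta\subset T(S)$ be a complex geodesic and let $U\subset\Delta$ be a bounded Jordan domain. Let $M$ be a compact surface with connected boundary. If a continuous map $f:M\to T(S)$ takes $\partial M$ homeomorphically onto $\partial U$, then
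$$
\mathcal{H}^2(f(M))\geq\mathcal{H}^2(U).
$$
\end{prop}

\begin{proof}
Let $r$ be the retraction from Theorem \ref{thm:main}. If $r\circ f$ omitted a point $Z\in U$, then $\partial U$ would be homologous to zero modulo $2$ in $\Delta\setminus\{Z\}$. This is impossible, since $\partial U$ winds once around $Z$. Hence $U\subset r(f(M))$, and $r$ does not increase Hausdorff measure.
\end{proof}

For surfaces of finite type, the strict inequality in Theorem \ref{thm:finite} forces minimizers to lie in the disk.

\begin{prop}
\label{prop:network}
Let $S$ be of finite type and let $\Delta$ be a Teichm\"uller disk. Consider a finite connected graph with positive weights $c_{jk}$ on its edges, and a number $p\geq 1$. Prescribe points $X_j\in\Delta$ for a non-empty set of vertices $j$, and let the points $X_j\in T(S)$ for the other vertices vary. Then every configuration which minimizes
$$
\sum_{\text{edges }jk}c_{jk}\,d(X_j,X_k)^p
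$$
is contained in $\Delta$.
\end{prop}

\begin{proof}
Suppose that a configuration is not contained in $\Delta$. Since the graph is connected, some edge has exactly one endpoint in $\Delta$. The retraction of Theorem \ref{thm:finite} fixes the prescribed points, shortens this edge, and lengthens no edge.
\end{proof}

Finally, let $G$ be a group of mapping classes which preserves $\Delta$ and acts freely on it. Assume that $C=\Delta/G$ has finite area, so that $C$ is a finite cover of a Teichm\"uller curve. The maps from $C$ to the moduli orbifold which are homotopic to the natural one lift to $G$-equivariant maps $f:\Delta\to T(S)$. For such a map of class $C^1$, let $\|df\|$ be the operator norm of its differential for the Teichm\"uller norm. It descends to a function on $C$, and we define the {\it energy} of $f$ as the integral of its square.

\begin{thm}
\label{thm:energy}
Let $S$ be of finite type and let $C=\Delta/G$ be as above. Every $G$-equivariant map $f:\Delta\to T(S)$ of class $C^1$ satisfies
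$$
\int_C\|df\|^2\,dA\geq\Area(C).
$$
Equality holds if and only if $f$ is the inclusion.
\end{thm}

\begin{proof}
The inclusion gives equality. Let $f$ be any map of finite energy. By Theorem \ref{thm:finite}, the map $u=r\circ f:\Delta\to\Delta$ is $G$-equivariant and of class $C^1$, and its Jacobian $J$ satisfies
\begin{equation}
\label{eq:jacobian}
|J|\leq\|du\|^2\leq\|df\|^2 .
\end{equation}
The geodesic homotopy from the identity to $u$ is equivariant, so it descends to $C$. We show that
\begin{equation}
\label{eq:degree}
\int_CJ\,dA=\Area(C).
\end{equation}

Each cusp of $C$ is conformally a half-infinite cylinder, foliated by closed horocycles $c_t$ with $t\geq 0$. The energy of $u$ is finite and conformally invariant. By the Cauchy--Schwarz inequality, the squared length of $u(c_t)$ is integrable in $t$. So $C$ has an exhaustion by compact surfaces $C_j$, bounded by horocycles, such that the lengths of both $\partial C_j$ and $u(\partial C_j)$ tend to zero.

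By Stokes' theorem, $\int_{C_j}(J-1)\,dA$ is the sum of the signed areas of the annuli swept out by the components of $\partial C_j$ during the homotopy. Each annulus lifts to the covering $\mathbb{H}/\langle z\mapsto z+1\rangle$ which corresponds to its cusp. There the area form is the differential of $dx/4y$, a form of constant norm. Hence the signed area of the annulus is bounded by a constant times the length of its boundary, which tends to zero. This proves (\ref{eq:degree}). The inequality in the theorem follows from (\ref{eq:jacobian}) and (\ref{eq:degree}).

Suppose that equality holds. Then $J=\|du\|^2=\|df\|^2$ everywhere, so $u$ is holomorphic. The Schwarz lemma gives $J\leq 1$, and then (\ref{eq:degree}) gives $J=1$. Thus $u$ is a conformal automorphism of $\Delta$ which commutes with the lattice $G$, and it is the identity. We now have $\|d(r\circ f)\|=\|df\|=1$ at every point. Since (\ref{eq:contraction}) is strict outside $\Delta$, the image of $f$ lies in $\Delta$. Therefore $f=r\circ f$ is the inclusion.
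\end{proof}

\begin{thebibliography}{99}

\bibitem{Antonakoudis} S. Antonakoudis, {\it Isometric disks are holomorphic}, Invent. Math. 207 (2017), 1289--1299.

\bibitem{AANZ} P. Apisa, J. Aygun, D. Novikov and A. Zimmer, {\it The converse of Kra's theorem}, preprint, 2026, arXiv:2611.35276.

\bibitem{Bers} L. Bers, {\it An approximation theorem}, J. Analyse Math. 14 (1965), 1--4.

\bibitem{BCG} G. Besson, G. Courtois and S. Gallot, {\it Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. 5 (1995), 731--799.

\bibitem{DE} A. Douady and C. J. Earle, {\it Conformally natural extension of homeomorphisms of the circle}, Acta Math. 157 (1986), 23--48.

\bibitem{DLR} M. Duchin, C. J. Leininger and K. Rafi, {\it Length spectra and degeneration of flat metrics}, Invent. Math. 182 (2010), 231--277.

\bibitem{EKK} C. J. Earle, I. Kra and S. L. Krushkal, {\it Holomorphic motions and Teichm\"uller spaces}, Trans. Amer. Math. Soc. 343 (1994), 927--948.

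\bibitem{EL} C. J. Earle and Z. Li, {\it Isometrically embedded polydisks in infinite dimensional Teichm\"uller spaces}, J. Geom. Anal. 9 (1999), 51--71.

\bibitem{GardinerApprox} F. P. Gardiner, {\it Approximation of infinite-dimensional Teichm\"uller spaces}, Trans. Amer. Math. Soc. 282 (1984), 367--383.

\bibitem{GardinerActa} F. P. Gardiner, {\it Measured foliations and the minimal norm property for quadratic differentials}, Acta Math. 152 (1984), 57--76.

\bibitem{GardinerBook} F. P. Gardiner, {\it Teichm\"uller theory and quadratic differentials}, Wiley, New York, 1987.

\bibitem{GardinerMasur} F. P. Gardiner and H. Masur, {\it Extremal length geometry of Teichm\"uller space}, Complex Variables Theory Appl. 16 (1991), 209--237.

\bibitem{GM} D. Gekhtman and V. Markovic, {\it Classifying complex geodesics for the Carath\'eodory metric on low-dimensional Teichm\"uller spaces}, J. Anal. Math. 140 (2020), 669--694.

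\bibitem{HM} J. Hubbard and H. Masur, {\it Quadratic differentials and foliations}, Acta Math. 142 (1979), 221--274.

\bibitem{Kerckhoff} S. Kerckhoff, {\it The asymptotic geometry of Teichm\"uller space}, Topology 19 (1980), 23--41.

\bibitem{Kra} I. Kra, {\it The Carath\'eodory metric on abelian Teichm\"uller disks}, J. Analyse Math. 40 (1981), 129--143.

\bibitem{Lempert} L. Lempert, {\it Holomorphic retracts and intrinsic metrics in convex domains}, Anal. Math. 8 (1982), 257--261.

\bibitem{LinSu} K. Lin and W. Su, {\it The Carath\'eodory metric on Teichm\"uller space of genus two surface}, preprint, 2026, arXiv:2602.09751.

\bibitem{LinMarkovic} Y. Lin and V. Markovic, {\it Carath\'eodory's metric on Teichm\"uller spaces}, preprint, 2026, arXiv:2603.21037.

\bibitem{MS} A. Marden and K. Strebel, {\it The heights theorem for quadratic differentials on Riemann surfaces}, Acta Math. 153 (1984), 153--211.

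\bibitem{Markovic} V. Markovic, {\it Carath\'eodory's metrics on Teichm\"uller spaces and $L$-shaped pillowcases}, Duke Math. J. 167 (2018), 497--535.

\bibitem{Masur} H. Masur, {\it On a class of geodesics in Teichm\"uller space}, Ann. of Math. 102 (1975), 205--221.

\bibitem{McMullen} C. McMullen, {\it Billiards and Teichm\"uller curves on Hilbert modular surfaces}, J. Amer. Math. Soc. 16 (2003), 857--885.

\bibitem{Minsky1} Y. Minsky, {\it Teichm\"uller geodesics and ends of hyperbolic $3$-manifolds}, Topology 32 (1993), 625--647.

\bibitem{Minsky2} Y. Minsky, {\it Quasi-projections in Teichm\"uller space}, J. Reine Angew. Math. 473 (1996), 121--136.

\bibitem{TW} R. Tang and R. C. H. Webb, {\it Shadows of Teichm\"uller discs in the curve graph}, Int. Math. Res. Not. 2018, 3301--3341.

\end{thebibliography}

\end{document}
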